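\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Eg}{\mathbf{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title{The sharp range of $L^p$ interaction potentials in the microscopic derivation of Gibbs measures for nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
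\maketitle

\begin{abstract}
We consider the high-temperature limit of a Bose gas on $\mathbb T^d$, $d=2,3$, with an arbitrary interaction potential $w\in L^p$ of positive type. The singularities of $w$ may be attractive. For $p>d/2$ we prove that the grand canonical ensemble, with no modification and no regularisation of $w$, converges to the Gibbs measure of the nonlocal nonlinear Schr\"odinger equation as soon as it exists at one temperature. It exists for all such $w$ with $\int w>0$ if and only if $p\geq 3/2$ when $d=2$, and $p\geq 3/\sqrt2$ when $d=3$.

For regularised potentials, Sohinger obtained the limit for a modified ensemble, with $p>3$ when $d=3$. We remove the modification and replace his hypotheses by the necessary and sufficient condition $\sum_k\hat w(k)/(1+|k|^2)<\infty$, which holds for all $p>d/2$. The proofs rest on an exponential estimate for the boson point process and on a lower bound for pair interactions of positive type.
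\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setup of problem}

Let $\Lambda=\mathbb R^d/\mathbb Z^d$ with $d\in\{2,3\}$, and fix $\kappa>0$. The \emph{one-body Hamiltonian} $h=-\Delta+\kappa$ on $\mathfrak H=L^2(\Lambda)$ has eigenfunctions $e_k(x)=\ee^{2\pi\ii k\cdot x}$ and eigenvalues $\lambda_k=4\pi^2|k|^2+\kappa$, $k\in\mathbb Z^d$. An \emph{interaction potential} is a real even function $w\in L^1(\Lambda)$. It is of \emph{positive type} if $\hat w\geq0$. The nonlocal \emph{nonlinear Schr\"odinger equation} $\ii\partial_tu=hu+(w*|u|^2)u$ has the formal invariant \emph{Gibbs measure}
\begin{equation}\label{formal}
\frac1Z\exp\Big(-\langle u,hu\rangle-\frac12\iint|u(x)|^2\,w(x-y)\,|u(y)|^2\,\dd x\,\dd y\Big)\,\dd u\,,
\end{equation}
which was studied by Bourgain \cite{Bou97}. A \emph{microscopic derivation} of \eqref{formal} obtains its correlation functions from those of a Bose gas at temperature $\tau$, with pair interaction $w/\tau$, as $\tau\to\infty$.

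The first such derivation is due to Lewin, Nam, and Rougerie \cite{LNR15}, and covers $d=1$. For $d=2,3$ a renormalisation is needed. Fr\"ohlich, Knowles, Schlein, and Sohinger \cite{FKSS17} treated bounded $w$ for a modified thermal state. Sohinger \cite{Soh} extended this to $w\in L^p$ of positive type, with $p>1$ for $d=2$ and $p>3$ for $d=3$. His result uses the same modified state, and in the quantum problem $w$ is replaced by a bounded potential $w_\tau$. The true Gibbs state was treated in \cite{LNR21} for sufficiently smooth $w$ and in \cite{FKSS22} for continuous $w$. Recently Nam, Zhu, and Zhu \cite{NZZ26} treated it for the unbounded Bessel potentials $\hat w(k)=(1+|k|^2)^{-\beta/2}$ with $d=2$ and $3/2<\beta\leq2$. Potentials of shrinking range lead to local field theories, which is a different problem; see \cite{FKSS25,NZZ25,Liang}.

In this paper we return to the class considered in \cite{Soh}, namely all $L^p$ potentials of positive type. We determine the exact range of $p$ for which the true Gibbs state has the limit \eqref{formal}.

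\subsubsection*{Notation and conventions}
We take $\tau\geq1$ and write $\nu=1/\tau$. Constants $C,c>0$ may depend on $d,\kappa,p$, and on a fixed potential $w$, but not on $\tau$ or the number of particles. We write $\|\cdot\|_p$ for the norm of $L^p(\Lambda)$ and $\|\cdot\|_{\Sch^p}$ for Schatten norms. Fix a smooth, radial, nonincreasing function $\chi$ on $\mathbb R^d$ which equals $1$ for $|\xi|\leq1/2$ and $0$ for $|\xi|\geq1$. For dyadic $J\geq1$ we split $v=v_{\leq J}+v_{>J}$, where $\hat v_{\leq J}(k)=\chi(k/2J)\hat v(k)$. If $v$ is of positive type, so are both parts.

\subsection{The classical system and Gibbs measures}

Let $(\omega_k)_{k\in\mathbb Z^d}$ be independent standard complex Gaussians with joint law $\mu$. The \emph{classical free field} is $\phi=\sum_k\phi_ke_k$ with $\phi_k=\lambda_k^{-1/2}\omega_k$. Let $\phi_{[K]}$ be the sum over $|k|\leq K$, let $\varrho_{[K]}=\sum_{|k|\leq K}\lambda_k^{-1}$, and set
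\[
Q_{[K]}(w)=\frac12\iint\big(|\phi_{[K]}(x)|^2-\varrho_{[K]}\big)\,w(x-y)\,\big(|\phi_{[K]}(y)|^2-\varrho_{[K]}\big)\,\dd x\,\dd y\,.
\]

\begin{definition}[Admissible potentials]\label{def:adm}
Let $\|v\|_*=\sup_k|\hat v(k)|+\sum_k|\hat v(k)|/\lambda_k$. A potential $w\in L^1$ of positive type is \emph{admissible} if $\|w\|_*<\infty$. A \emph{regularisation} of $w$ is a family $(w_\tau)$ of continuous potentials of positive type with $\|w_\tau-w\|_*\to0$ and $w_\tau(0)/\tau\to0$ as $\tau\to\infty$.
\end{definition}

\begin{lemma}\label{lem:Lp}
If $p>d/2$, then $\|v\|_*\leq C\|v\|_p$. There is a potential of positive type in $L^{d/2}$ which is not admissible.
\end{lemma}

\begin{lemma}[Definition of $W$]\label{lem:W}
Let $w\in L^1$ be of positive type. Then $Q_{[K]}(w)-\int Q_{[K]}(w)\,\dd\mu$ converges in $L^2(\mu)$ as $K\to\infty$ if and only if $w$ is admissible. In this case the limit $W(w)$ satisfies $\ee^{-W(w)}\in L^2(\mu)$.
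\end{lemma}

These lemmas are proved in Appendix \ref{app} and Section \ref{sec:classical} respectively. For admissible $w$ and $r\geq0$ we define operators on $\mathfrak H^{(r)}=L^2_{\rm sym}(\Lambda^r)$ by
\[
\Gamma^w_r=\int|\phi^{\otimes r}\rangle\langle\phi^{\otimes r}|\,\ee^{-W(w)}\,\dd\mu\,,\qquad Z^w=\Gamma_0^w\,,\qquad\gamma_r^w=\Gamma_r^w/Z^w\,.
\]
The $\gamma_r^w$ are the \emph{classical correlation functions} of the Gibbs measure $\ee^{-W(w)}\dd\mu/Z^w$. Subtracting a constant from the interaction does not change this measure, so it is the measure of \cite{Soh} whenever the latter is defined.

\subsection{The quantum system and Gibbs states}

Let $\mathcal F=\bigoplus_{n\geq0}\mathfrak H^{(n)}$ be the bosonic Fock space, with number operator $\N$ and creation and annihilation operators $b^*(x),b(x)$. On the $n$-particle sector put
\[
T=\sum_{i=1}^nh_i\,,\qquad P_v=\sum_{i<j}v(x_i-x_j)\,.
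\]
The \emph{free Hamiltonian} is $H_0=\nu T$. We write $\E\mathcal A=\tr(\mathcal A\,\ee^{-H_0})/\tr\ee^{-H_0}$ for the free state and $\varrho=\nu\,\E\N$ for its density. The centred density modes are $\rho_k=\nu\sum_ie_k(x_i)-\varrho\one_{k=0}$. For $\hat v\in\ell^1$ let
\begin{equation}\label{Wtau}
Q_\tau(v)=\frac12\sum_k\hat v(k)\,|\rho_k|^2\,,\qquad W_\tau(v)=Q_\tau(v)-\E Q_\tau(v)\,.
\end{equation}
The operator $Q_\tau(v)$ is the renormalised interaction of \cite{FKSS17,Soh}. It contains the self-energy $\nu^2v(0)\N/2$, which is meaningless for unbounded $v$. For $w\in L^p$ with $p>d/2$ we therefore use the \emph{unregularised interaction}
\begin{equation}\label{Utau}
U_\tau(w)=\nu^2P_w-\hat w(0)\,\varrho\,\nu\N-c_\tau\,,
\end{equation}
where the constant $c_\tau$ is fixed by $\E U_\tau(w)=0$. Thus $\ee^{-H_0-U_\tau(w)}$ is the ordinary grand canonical ensemble with pair potential $w/\tau$, temperature $\tau$, and a shifted chemical potential. Expanding the squares in \eqref{Wtau} gives
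\begin{equation}\label{UW}
U_\tau(v)=W_\tau(v)-\tfrac12\nu\,v(0)\,\rho_0\qquad\text{if }\hat v\in\ell^1\,.
\end{equation}

By an \emph{interaction} we mean a multiplication operator $F=P_v+f(\N)$, with $v\in L^p$ for some $p>d/2$. Then $H_0+F$ is defined in each sector as a form sum. We allow $f(n)=+\infty$, which removes the $n$-particle sector. Define
\begin{equation}\label{Gamma}
\Gamma_r[F](\mathbf x;\mathbf y)=\frac{\nu^r\tr\big(b^*(y_1)\cdots b^*(y_r)\,b(x_1)\cdots b(x_r)\,\ee^{-H_0-F}\big)}{\tr\ee^{-H_0}}\,.
\end{equation}
The \emph{relative partition function} is $Z[F]=\Gamma_0[F]$, and the \emph{quantum correlation functions} are $\gamma_r[F]=\Gamma_r[F]/Z[F]$. We say that a family $(F_\tau)$ \emph{has classical limit $w$} if
\begin{equation}\label{limit}
\lim_{\tau\to\infty}Z[F_\tau]=Z^w\qquad\text{and}\qquad\lim_{\tau\to\infty}\big\|\gamma_r[F_\tau]-\gamma_r^w\big\|_{\Sch^2}=0\quad\text{for all }r\geq1\,.
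\end{equation}
Equivalently, $\Gamma_r[F_\tau]\to\Gamma_r^w$ in $\Sch^2$ for all $r\geq0$.

\begin{definition}[Stable potentials]
A potential $w\in L^p$, $p>d/2$, is \emph{stable} if $T+\alpha P_w\geq-C\N$ on $\mathcal F$ for some $\alpha>0$ and $C<\infty$.
\end{definition}

Every $w\geq0$ is stable. If $w$ is not stable, then the grand canonical partition function is infinite at every temperature and every chemical potential.

\subsection{Statement of the main results}

We begin with regularised potentials.

\begin{theorem}[Convergence for regularised potentials]\label{thm:reg}
Let $w\in L^1$ be of positive type.
\begin{itemize}
\item[(i)] If $w$ is admissible and $(w_\tau)$ is a regularisation of $w$, then $W_\tau(w_\tau)$ has classical limit $w$.
\item[(ii)] If $w$ is not admissible, then $Z[W_\tau(w_\tau)]\to\infty$ for all continuous $w_\tau$ of positive type with $\hat w_\tau\to\hat w$ pointwise.
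\end{itemize}
\end{theorem}

Without regularisation, the limit holds whenever the Gibbs state exists.

\begin{theorem}[Convergence for unregularised potentials]\label{thm:unreg}
Let $w\in L^p$, $p>d/2$, be of positive type. The following are equivalent.
\begin{itemize}
\item[(a)] $w$ is stable.
\item[(b)] $Z[U_\tau(w)]<\infty$ for some $\tau$.
\item[(c)] $Z[U_\tau(w)]<\infty$ for all large $\tau$, and $U_\tau(w)$ has classical limit $w$.
\end{itemize}
Whether or not $w$ is stable, $U_\tau(w)$ restricted to $\N\leq\tau^2$ has classical limit $w$.
\end{theorem}

\begin{theorem}[The sharp range]\label{thm:sharp}
Let
\[
p_2=\frac32\,,\qquad p_3=\frac3{\sqrt2}\,.
\]
\begin{itemize}
\item[(i)] If $w\in L^{p_d}$ is of positive type and $\hat w(0)>0$, then $Z[U_\tau(w)]<\infty$ for all $\tau$, and $U_\tau(w)$ has classical limit $w$.
\item[(ii)] There is a potential $w$ of positive type with $\hat w(0)=1$ which belongs to $L^p$ for all $p<p_d$ and is not stable.
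\item[(iii)] If $w\in L^p$, $p>d/2$, is of positive type and unbounded, and $\hat w(0)=0$, then $w$ is not stable.
\end{itemize}
\end{theorem}

Let us compare these statements with earlier work. Theorem \ref{thm:reg} applies to all potentials in \cite[Theorems 1.9 (ii) and 1.10]{Soh}, with the regularisations constructed there. It concerns the Gibbs state itself, whereas \cite{Soh} uses $\ee^{-\eta H_0}\ee^{-(1-2\eta)H_0-Q_\tau(w_\tau)}\ee^{-\eta H_0}$ with $\eta>0$. For $d=3$ it lowers $p>3$ to $p>3/2$, and it allows $\|w_\tau\|_\infty=o(\tau)$ in place of $\tau^\beta$ with $\beta<1/2$. For $d=2$ and $w\in L^1$ it needs neither $w\geq0$ nor power decay of $\hat w$. The restriction $p>3$ in \cite{Soh} ensures that the mean of $Q_{[K]}(w)$ stays bounded. This mean cancels from the correlation functions.

Theorem \ref{thm:unreg} covers the Bessel potentials for all $\beta>d-2$, since they are nonnegative. For $d=2$ this extends the range $\beta>3/2$ of \cite{NZZ26}. Theorem \ref{thm:sharp} (i) allows Coulomb singularities of both signs in three dimensions. The instability in part (ii) is of the kind found by Dyson \cite{Dyson} for charged bosons. For Coulomb forces the matching lower bound is due to Conlon, Lieb, and Yau \cite{CLY}. Part (i) requires a bound of this type for potentials with no structure beyond positive type.

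Beyond the admissible class, classical measures for Bessel-type potentials are constructed with a further divergent mass counterterm \cite{Bri,OOT}. We do not consider that renormalisation, and we obtain no rate in \eqref{limit}.

\subsection{Strategy of proof}

We reduce the convergence statements to the following known result.

\begin{proposition}[{\cite[Theorem 3.1]{LNR21}, \cite{FKSS22}}]\label{prop:known}
If $v$ is a trigonometric polynomial of positive type, then $W_\tau(v)$ has classical limit $v$.
\end{proposition}

The references state this for the uncentred interactions. That is equivalent, because the quantum mean converges to the classical one by \eqref{wick} below.

The reduction uses two new estimates. Proposition \ref{prop:exp} bounds $\E\,\ee^{-W_\tau(v)}$ even when $\E Q_\tau(v)$ diverges. Proposition \ref{prop:lower} bounds each dyadic piece of a pair interaction from below. For each particle separately, the loss is the smaller of its self-energy and its second-order perturbation energy. Balancing these two quantities gives the exponents $p_d$, and Bogoliubov trial states show that they are sharp.

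\subsection{Structure of the paper}
Section \ref{sec:quantum} contains the quantum estimates for regularised potentials. Section \ref{sec:classical} treats the classical system and proves Theorem \ref{thm:reg}. Theorem \ref{thm:unreg} is proved in Section \ref{sec:unreg} and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}. Appendix \ref{app} contains auxiliary results on potentials.

\section{Analysis of the quantum system}\label{sec:quantum}

\subsection{General framework}

The \emph{quantum Green function} $G_\tau=\nu(\ee^{\nu h}-1)^{-1}$ is a Fourier multiplier with symbol $g(k)\leq\lambda_k^{-1}\ee^{-\nu\lambda_k/2}$. Put $\Pi=g*g$. Since $d\leq3$,
\begin{equation}\label{basic}
\varrho=\sum_kg(k)\leq C\tau^{1/2}\,,\qquad\Pi(k)\leq(\lambda^{-1}*\lambda^{-1})(k)\leq C\lambda_k^{-1/2}\,.
\end{equation}
The inequality $\lambda_l^{-1}\lambda_{l-k}^{-1}\leq2\lambda_k^{-1}(\lambda_l^{-1}+\lambda_{l-k}^{-1})$ and $\lambda^{-1}\in\ell^2$ give
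\begin{equation}\label{fock}
\big\|\lambda^{-1}\,(|\hat v|*\lambda^{-1})\big\|_{\ell^2}\leq C\|v\|_*\,.
\end{equation}
By Wick's theorem,
\begin{equation}\label{wick}
\E|\rho_k|^2=\Pi(k)+\nu\varrho\leq C\,,\qquad\nu^2\,\E P_v=\frac12\int v(x)\big(\varrho^2+G_\tau(x;0)^2\big)\,\dd x\,.
\end{equation}
As $|G_\tau(x;0)|\leq\varrho$, we have $|c_\tau|\leq C\tau$ in \eqref{Utau}. The weight $\ee^{t\rho_0}$ turns the free state into the free state with $\kappa-t$ in place of $\kappa$. So the second derivative of $\log\E\,\ee^{t\rho_0}$ is a variance controlled by \eqref{wick}. Since $\E\rho_0=0$, it follows that
\begin{equation}\label{rho0}
\E\,\ee^{t\rho_0}\leq C\qquad\text{for }0\leq t\leq\kappa/2\,.
\end{equation}

We recall Ginibre's path representation \cite{Gin}; see also \cite{FKSSloop}. Let $\mathbb W_t^{x,y}$ be the Brownian bridge measure of total mass $\ee^{-th}(x;y)$. Let $\mathbb P$ be the probability measure on finite families of paths $X(t)$, $0\leq t\leq\nu$, which is proportional to
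\[
\sum_{n\geq0}\frac1{n!}\sum_{\pi\in S_n}\int_{\Lambda^n}\dd\mathbf x\,\bigotimes_{i=1}^n\mathbb W_\nu^{x_i,x_{\pi(i)}}\,.
\]
For every $t$, the unordered configuration $X(t)$ has the law of the particle positions $X$ in the free state. We therefore also write $\E$ for the expectation under $\mathbb P$. The Feynman--Kac formula applies to pair potentials in $L^p$, $p>d/2$, and gives
\[
Z[F]=\E\,\ee^{-\bar F}\,,\qquad\bar F=\tau\int_0^\nu F(X(t))\,\dd t\,.
\]
Applying it to \eqref{Gamma} and following the permutation from each $x_i$ until it reaches some $y_j$, one obtains
\begin{equation}\label{ginibre}
\Gamma_r[F](\mathbf x;\mathbf y)=\nu^r\sum_{\pi\in S_r}\sum_{\ell_1,\dots,\ell_r\geq1}\int\prod_{i=1}^r\mathbb W_{\ell_i\nu}^{x_i,y_{\pi(i)}}(\dd\omega_i)\;\E\exp\Big(-\tau\int_0^\nu F\big(X(t)\cup\zeta(t)\big)\,\dd t\Big)\,.
\end{equation}
Here $\zeta(t)$ consists of the points $\omega_i(t+j\nu)$ with $1\leq i\leq r$ and $0\leq j<\ell_i$.

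\begin{lemma}\label{lem:path}
Let $F,F'$ be interactions, $r\geq0$, and $0<\theta<1$.
\begin{itemize}
\item[(i)] $\|\Gamma_r[(1-\theta)F+\theta F']\|_{\Sch^2}\leq\|\Gamma_r[F]\|_{\Sch^2}^{1-\theta}\,\|\Gamma_r[F']\|_{\Sch^2}^\theta$.
\item[(ii)] $\|\Gamma_r[F]\|_{\Sch^2}\leq C_r\sup_\zeta\E\,\ee^{-F(X\cup\zeta)}$, where $\zeta$ ranges over finite configurations.
\item[(iii)] $\|\Gamma_r[F]\|_{\Sch^2}\leq\tr\big((\nu\N)^r\ee^{-H_0-F}\big)/\tr\ee^{-H_0}$.
\end{itemize}
\end{lemma}

\begin{proof}
The $\Sch^2$ norm is the $L^2$ norm of the nonnegative kernel \eqref{ginibre}. H\"older's inequality gives (i). Jensen's inequality in $t$ bounds the kernel by the supremum in (ii) times the kernel of $\Gamma_r[0]$, and $\|\Gamma_r[0]\|_{\Sch^2}\leq r!\|h^{-1}\|_{\Sch^2}^r$. For (iii), bound the $\Sch^2$ norm of the positive operator $\Gamma_r[F]$ by its trace.
\end{proof}

\subsection{Comparison of two ensembles}

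The second half of the next proof follows the passage from states to density matrices in \cite{LNR21}.

\begin{lemma}\label{lem:compare}
Let $F,F'$ be interactions, with $F'$ finite, and let $r\geq0$, $L\geq1$. Suppose that $Z[2F]$, $Z[2F']$, $\|\Gamma_l[F]\|_{\Sch^2}$ and $\|\Gamma_l[F']\|_{\Sch^2}$ are at most $L$ for $0\leq l\leq2r$. Then
\[
\|\Gamma_r[F]-\Gamma_r[F']\|_{\Sch^2}\leq C_rL\,\Delta^{1/4}\,,\qquad\Delta=\E\min\{1,|\bar F-\bar F'|\}\,.
\]
\end{lemma}

\begin{proof}
Let $S=\ee^{-(H_0+F)/2}/(\tr\ee^{-H_0})^{1/2}$, and define $S'$ likewise. The Golden--Thompson inequality in each sector gives $\tr SS'\geq Z[(F+F')/2]$. Hence
\[
\|S-S'\|_{\Sch^2}^2\leq\E\big(\ee^{-\bar F/2}-\ee^{-\bar F'/2}\big)^2\leq\E\Big[\big(\ee^{-\bar F}+\ee^{-\bar F'}\big)\min\{1,|\bar F-\bar F'|\}\Big]\leq2(L\Delta)^{1/2}\,.
\]
Let $\xi$ be self-adjoint on $\mathfrak H^{(r)}$ with $\|\xi\|_{\Sch^2}\leq1$, and put
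\[
\Theta(\xi)=\nu^r\int\xi(\mathbf x;\mathbf y)\,b^*(x_1)\cdots b^*(x_r)\,b(y_1)\cdots b(y_r)\,\dd\mathbf x\,\dd\mathbf y\,,
\]
so that $\tr(\xi\Gamma_r[F])=\tr(\Theta(\xi)S^2)$. Normal ordering gives $\Theta(\xi)^2=\sum_{j=0}^rj!\binom rj^2\nu^j\Theta(\xi_j)$. Here $\xi_j$ is the $(2r-j)$-particle kernel obtained by contracting two copies of $\xi$ in $j$ variables and symmetrising. By Cauchy--Schwarz, $\|\xi_j\|_{\Sch^2}\leq1$. Thus $\|\Theta(\xi)S\|_{\Sch^2}^2\leq C_rL$, and the same holds for $S'$. Writing $S^2-S'^2=S(S-S')+(S-S')S'$, we get
\[
\big|\tr\xi(\Gamma_r[F]-\Gamma_r[F'])\big|\leq C_rL^{1/2}\|S-S'\|_{\Sch^2}\,.
\]
Now take the supremum over $\xi$.
\end{proof}

\subsection{The exponential estimate}

\begin{proposition}\label{prop:exp}
There are $c_0\in(0,1]$ and $C$, depending only on $d$ and $\kappa$, with the following property. If $v$ is continuous and of positive type and $\|v\|_*+\nu v(0)\leq c_0$, then
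\[
\E\,\ee^{-W_\tau(v)(X\cup\zeta)}\leq C\qquad\text{for every finite configuration }\zeta\,.
\]
\end{proposition}

The proof starts from a Hubbard--Stratonovich transformation, as in \cite{FKSS22}, but with a time-independent field. Its last step is a variational argument in the spirit of \cite{BG}.

\begin{proof}
Since $Q_\tau(v)\geq Q_\tau(v_{\leq J})$ and $\E Q_\tau(v_{\leq J})\to\E Q_\tau(v)$ as $J\to\infty$, we may assume that $v$ is a trigonometric polynomial. For a function $u$ write $[u]=G_\tau^{1/2}uG_\tau^{1/2}$. Regarding $\Pi$ as a Fourier multiplier, we have
\begin{equation}\label{bracket}
\tr[u]=\varrho\int u\,,\quad\|[u]\|_{\Sch^1}\leq\varrho\|u\|_1\,,\quad\tr\big([u][u']\big)=\int u'\,\Pi u\,,\quad\|[u]\|_{\Sch^2}\leq C\|u\|_2\,.
\end{equation}

Let $\sigma$ be the centred real Gaussian field with covariance $v(x-y)$, and let $\Eg$ be its expectation. Then
\[
\ee^{-Q_\tau(v)(X\cup\zeta)}=\Eg\exp\Big(\ii\nu\sum_{x\in X\cup\zeta}\sigma(x)-\ii\varrho\int\sigma\Big)\,.
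\]
Put $a=\tau\sin\nu\sigma$, $A=[a]$, and $B=[\tau(1-\cos\nu\sigma)]\geq0$. The formula for the trace of a second-quantised contraction gives
\[
\E\prod_{x\in X}\ee^{\ii\nu\sigma(x)}=\frac{\det(1-\ee^{-\nu h})}{\det(1-\ee^{\ii\nu\sigma}\ee^{-\nu h})}=\frac1{\det(1+B-\ii A)}\,.
\]
The remaining factors have modulus one. So, uniformly in $\zeta$,
\begin{equation}\label{HS}
\E\,\ee^{-Q_\tau(v)(X\cup\zeta)}\leq\Eg\,\ee^{-f(\sigma)}\,,\qquad f(\sigma)=\log|\det(1+B-\ii A)|\,.
\end{equation}
We use repeatedly that $\|(1+tB-\ii A)^{-1}\|\leq1$ for $t\geq0$.

\emph{Step 1: moments.} Both $|a-\sigma|$ and $\tau(1-\cos\nu\sigma)$ are at most $\nu\sigma^2/2$. As $\nu v(0)\leq1$, this gives $\Eg\|a-\sigma\|_2^4+\Eg\|B\|_{\Sch^2}^2\leq C$. Write $[\sigma]=\sum_j\xi_jA_j$ with independent standard real Gaussians $\xi_j$ and self-adjoint $A_j$. Since $\tr(A_iA_j)^2\leq\tr A_i^2A_j^2$, Wick's theorem yields $\Eg\tr[\sigma]^4\leq3\tr(\Eg[\sigma]^2)^2$. The operator $\Eg[\sigma]^2$ is the multiplier $g\,(\hat v*g)$. By \eqref{fock} and \eqref{bracket} we conclude that
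\begin{equation}\label{moments}
\Eg\|A\|_{\Sch^4}^4+\Eg\|B\|_{\Sch^2}^2\leq C\,.
\end{equation}

\emph{Step 2: the mean of $f$.} At $t=0$, the function $t\mapsto\log|\det(1+tB-\ii A)|$ has value $\frac12\tr\log(1+A^2)$ and derivative $\tr((1+A^2)^{-1}B)\geq\tr B-\tr A^2B$. Its second derivative is bounded by $\|B\|_{\Sch^2}^2$ for $t\geq0$. Hence
\[
f\geq\tfrac12\tr A^2+\tr B-C\big(\|A\|_{\Sch^4}^4+\|B\|_{\Sch^2}^2\big)\,.
\]
The covariance of $a$ is $\tau^2\ee^{-\nu^2v(0)}\sinh(\nu^2v)$. Powers of $v$ are of positive type, so its Fourier coefficients are at least $(1-\nu^2v(0))\hat v(k)$. Therefore
\[
\Eg\tr A^2\geq\sum_k\hat v(k)\Pi(k)-C\nu^2v(0)^2\,.
\]
Also $\Eg\tr B=\varrho\tau(1-\ee^{-\nu^2v(0)/2})\geq\frac12\nu\varrho\,v(0)-C$. By \eqref{wick} and \eqref{moments},
\begin{equation}\label{mean}
\Eg f\geq\E Q_\tau(v)-C\,.
\end{equation}

\emph{Step 3: derivatives of $f$.} Let $R=(1+B-\ii A)^{-1}$. The first two derivatives of $B-\ii A$ in a real direction $\eta$ are $D_1=[-\ii\eta\,\ee^{\ii\nu\sigma}]$ and $D_2=[\nu\eta^2\ee^{\ii\nu\sigma}]$. By \eqref{bracket} and $\nu\varrho\leq C$,
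\begin{equation}\label{hessian}
|\partial_\eta^2f|=\big|\re\tr\big(RD_2-(RD_1)^2\big)\big|\leq C_1\|\eta\|_2^2\,,
\end{equation}
where $C_1$ depends only on $d$ and $\kappa$. The resolvent identity gives $\|R-1-\ii A\|_{\Sch^2}\leq\|B\|_{\Sch^2}+\|A\|_{\Sch^4}^2$. Thus
\[
\partial_\eta f=\re\tr(RD_1)=\nu\varrho\int\eta\,a+\int\eta\cos(\nu\sigma)\,\Pi a+O\big(\|B\|_{\Sch^2}+\|A\|_{\Sch^4}^2\big)\|\eta\|_2\,.
\]
By \eqref{basic}, we have $\nu^2\varrho^2\,\Eg\|a\|_2^2\leq C\nu v(0)$ and $\Eg\|\Pi\sigma\|_2^2=\sum_k\hat v(k)\Pi(k)^2\leq C\|v\|_*$. Together with Step 1, this shows that the $L^2$ gradient satisfies $\Eg\|\nabla f\|_2^2\leq C$.

\emph{Step 4: concentration.} Write $\sigma$ as the image of a standard Gaussian vector $\xi$ under a linear map into $L^2$, of squared norm $\sup_k\hat v(k)\leq c_0$. Put $\tilde f(\xi)=f(\sigma)$. If $c_0C_1\leq1/2$, then the Hessian of $\tilde f$ is at least $-1/2$ by \eqref{hessian}, and $\Eg|\nabla\tilde f|^2\leq C$.

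Tilt the law of $\xi$ by $\ee^{-\tilde f}$, and let $\mathcal E$ be the relative entropy of the tilted law. By Talagrand's transport inequality \cite{Tal}, there is a coupling in which $\xi+y$ has the tilted law and $\Eg|y|^2\leq2\mathcal E$. Hence
\[
-\log\Eg\,\ee^{-f}=\Eg\tilde f(\xi+y)+\mathcal E\geq\Eg\Big[\tilde f(\xi)+\nabla\tilde f(\xi)\cdot y+\tfrac14|y|^2\Big]\geq\Eg f-\Eg|\nabla\tilde f|^2\,.
\]
The claim follows from \eqref{HS} and \eqref{mean}.
\end{proof}

\begin{corollary}\label{cor:exp}
\begin{itemize}
\item[(i)] If $\hat v\in\ell^1$, then $\E|W_\tau(v)|\leq C(\|v\|_*+\nu\|\hat v\|_{\ell^1})$.
\item[(ii)] Let $w$ be admissible and $r\geq0$. There is $C(r,w)$ such that, for every potential $u$ with $0\leq\hat u\leq4\hat w$ and every regularisation $(u_\tau)$ of $u$,
\[
\limsup_{\tau\to\infty}\|\Gamma_r[W_\tau(u_\tau)]\|_{\Sch^2}\leq C(r,w)\,.
\]
\end{itemize}
\end{corollary}

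\begin{proof}
(i) By linearity we may assume that $\hat v\geq0$ and $\|v\|_*+\nu v(0)=c_0$. Since $W_\tau(v)$ is centred, $\E|W_\tau(v)|=2\,\E\,W_\tau(v)_-\leq2\,\E\,\ee^{-W_\tau(v)}\leq C$.

(ii) By the Riemann--Lebesgue lemma, $\|w_{>J}\|_*\to0$ as $J\to\infty$. Fix $J$ with $4\|w_{>J}\|_*<c_0$. For large $\tau$, Proposition \ref{prop:exp} applies to $(u_\tau)_{>J}$. Moreover $W_\tau((u_\tau)_{\leq J})\geq-C\sum_{|k|\leq2J}\hat u_\tau(k)$ on all configurations, by \eqref{wick}. Now use Lemma \ref{lem:path} (ii).
\end{proof}

\section{Analysis of the classical system}\label{sec:classical}

\subsection{The classical interaction}

\begin{proof}[Proof of Lemma \ref{lem:W}]
Let $a(l)=\lambda_l^{-1}\one_{|l|\leq K}$, and set $\phi_l=0$ for $|l|>K$ in the next formula. By Wick's theorem, $Q_{[K]}(v)$ minus its mean is the orthogonal sum
\[
\sum_l(\hat v*a)(l)\,{:}|\phi_l|^2{:}\;+\;\frac12\sum_{k,l,l'}\hat v(k)\,{:}\bar\phi_l\,\phi_{l+k}\,\phi_{l'}\,\bar\phi_{l'+k}{:}\;,
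\]
where the colons denote Wick products. The first term has squared $L^2(\mu)$ norm $\sum_la(l)^2(\hat v*a)(l)^2$. For $v=w$, the term $l=0$ diverges as $K\to\infty$ unless $w$ is admissible. The second term has squared norm at most $\sum_k\hat v(k)^2(a*a)(k)^2$. By \eqref{basic} and \eqref{fock}, both sums are at most $C\|v\|_*^2$. If $\|v\|_*<\infty$, dominated convergence for the coefficients shows that the limit $W(v)$ exists. It is linear in $v$, and $\|W(v)\|_{L^2(\mu)}\leq C\|v\|_*$.

Let $w$ be admissible. Then $W(w_{\leq J})\to W(w)$ in $L^2(\mu)$. Each $W(w_{\leq J})$ is bounded below. By Proposition \ref{prop:known} and Corollary \ref{cor:exp} (ii),
\[
\int\ee^{-4W(w_{\leq J})}\,\dd\mu=\lim_{\tau\to\infty}Z[W_\tau(4w_{\leq J})]\leq C(0,w)\,.
\]
By uniform integrability, $\ee^{-W(w_{\leq J})}\to\ee^{-W(w)}$ in $L^2(\mu)$.
\end{proof}

Wick's theorem also gives $\|\langle\phi^{\otimes r},\xi\phi^{\otimes r}\rangle\|_{L^2(\mu)}\leq C_r\|\xi\|_{\Sch^2}$. By duality, $\Gamma_r^w$ is Hilbert--Schmidt, and the last line of the proof shows that
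\begin{equation}\label{classconv}
\lim_{J\to\infty}\|\Gamma_r^{w_{\leq J}}-\Gamma_r^w\|_{\Sch^2}=0\,.
\end{equation}

\subsection{Proof of Theorem \ref{thm:reg}}

(i) Apply Lemma \ref{lem:compare} to $F=W_\tau(w_\tau)$ and $F'=W_\tau(w_{\leq J})$. By Corollary \ref{cor:exp} (ii), its hypotheses hold for large $\tau$ with $L$ independent of $J$. By Corollary \ref{cor:exp} (i),
\[
\limsup_{\tau\to\infty}\Delta\leq\limsup_{\tau\to\infty}\E|W_\tau(w_\tau-w_{\leq J})|\leq C\|w_{>J}\|_*\,.
\]
Proposition \ref{prop:known} now gives
\[
\limsup_{\tau\to\infty}\|\Gamma_r[W_\tau(w_\tau)]-\Gamma_r^{w_{\leq J}}\|_{\Sch^2}\leq C_r\|w_{>J}\|_*^{1/4}\,.
\]
Let $J\to\infty$ and use \eqref{classconv}.

(ii) Consider the free state in which the single eigenvalue $\lambda_0=\kappa$ is replaced by $2\kappa$. Its entropy relative to the original free state is at most $\log2$. The value $g(0)$ is lowered by some $\epsilon$, and $\epsilon\to1/(2\kappa)$. By Wick's theorem, the expectation of $|\rho_k|^2$ is lowered by at least $2\epsilon g(k)$ for $k\neq0$, while that of $\rho_0^2$ stays bounded. The Gibbs variational principle gives
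\[
\log Z[W_\tau(w_\tau)]\geq\epsilon\sum_{k\neq0}\hat w_\tau(k)\,g(k)-C\,.
\]
Since $g(k)\to\lambda_k^{-1}$, the right-hand side diverges by Fatou's lemma.\qed

\section{Unregularised interaction potentials}\label{sec:unreg}

\subsection{General framework}

In this section $d/2<p<\infty$ and $s=d/p<2$. For dyadic $K\geq1$ define $v_K$ by $\hat v_K(k)=(\chi(k/2K)-\chi(k/K))\hat v(k)$. Its frequencies lie in $K/2<|k|<2K$, and it is of positive type if $v$ is.

Let $\psi$ be the Schwartz function on $\mathbb R^d$ with $\hat\psi(\xi)=\chi(4\xi)$. Define a finite measure $\mathsf m$ on $\mathbb R^d$, and a local average $v_K^\sharp\geq0$, by
\[
\mathsf m=\delta_0+\|\psi\|_{L^1}|\psi(z)|\,\dd z\,,\qquad v_K^\sharp(x)^2=\iint v_K\Big(x+\frac{z-z'}K\Big)^2\,\mathsf m(\dd z)\,\mathsf m(\dd z')\,.
\]
We have
\begin{equation}\label{bernstein}
\|v_K\|_q\leq CK^{s-d/q}\|v\|_p\ \ (q\geq p)\,,\qquad\|v_K^\sharp\|_q\leq C\|v_K\|_q\ \ (q\geq2)\,,\qquad v_K^\sharp\leq C\,\mathcal Mv\,,
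\end{equation}
where $\mathcal M$ is the Hardy--Littlewood maximal operator. The first two bounds are Bernstein's and Minkowski's inequalities. For the third, write $v_K(x)=\int\varphi(z)v(x-z/K)\,\dd z$ with a fixed Schwartz function $\varphi$. This gives $|v_K(x+y/K)|\leq C(1+|y|)^{d+1}\mathcal Mv(x)$, and $\mathsf m$ has all moments.

\subsection{A lower bound on the interaction}

\begin{proposition}\label{prop:lower}
There are $c_1\in(0,1]$ and $C$, depending only on $d$ and $p$, with the following property. Let $J\geq1$ be dyadic. Let $v$ be of positive type, with $\|v\|_p\leq c_1$ and $\hat v(k)=0$ for $|k|\leq J$. Then, as forms on $H^1(\Lambda^n)$,
\[
P_v\geq-\frac14T^>-C\sum_{i=1}^n\sum_{K\geq J}\min\Big\{K^s\|v\|_p\,,\;K^{-2}\sum_{j\neq i}v_K^\sharp(x_i-x_j)^2\Big\}\,.
\]
Here $T^>=\sum_ih_i^>$, and $h^>$ is the Fourier multiplier $\lambda_k\one_{|k|>J/8}$.
\end{proposition}

The idea is to bound the interaction below by a sum of screened fields, where the field acting on a particle is computed with that particle removed. This step is purely algebraic.

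\begin{lemma}\label{lem:matrix}
Let $\mathcal H$ be a real Hilbert space and $e\in\mathcal H$ a unit vector. Write $\mathbf e=(e,\dots,e)$. Let $O=(O_{ij})$ be a bounded self-adjoint operator on $\mathcal H^n$ with $O_{ii}=0$ and $O\geq-a$, where $0\leq a\leq1/2$. Let $O^{(i)}$ be $O$ with the $i$-th row and column removed, let $O_i=(O_{ij})_{j\neq i}\colon\mathcal H^{n-1}\to\mathcal H$, and put
\[
\Phi_i=O_i\,(1+O^{(i)})^{-1}\mathbf e\,.
\]
Then
\[
\langle\mathbf e,O\mathbf e\rangle\geq\sum_{i=1}^n\Big(\langle e,\Phi_i\rangle+\frac18\|\Phi_i\|^2-2\min\Big\{a\,,\;2\sum_{j\neq i}\|O_{ij}\|^2\Big\}\Big)\,.
\]
\end{lemma}

\begin{proof}
Let $D_i=O_i(1+O^{(i)})^{-1}O_i^*\geq0$ and $d_i=\|D_i\|$. Since $1+O^{(i)}\geq1/2$, we have $d_i\leq2\sum_j\|O_{ij}\|^2$. Given $\eta\in\mathcal H$, let $\eta'=-(1+O^{(i)})^{-1}O_i^*\eta$. Testing $O\geq-a$ on $(\eta,\eta')$ gives
\[
0\leq a\|\eta\|^2+2\langle\eta,O_i\eta'\rangle+\langle\eta',(1+O^{(i)})\eta'\rangle=a\|\eta\|^2-\langle\eta,D_i\eta\rangle\,.
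\]
Hence $d_i\leq a$ as well.

Let $c=(1+O)^{-1}\mathbf e$ and $y=Oc=\mathbf e-c$. As $(1+O)y=O\mathbf e$,
\begin{equation}\label{alg}
\langle\mathbf e,O\mathbf e\rangle-\langle\mathbf e,y\rangle=\langle O\mathbf e,y\rangle=\langle y,(1+O)y\rangle\geq\tfrac12\|y\|^2\,.
\end{equation}
The rows $j\neq i$ of $(1+O)c=\mathbf e$ say that $(c_j)_{j\neq i}=(1+O^{(i)})^{-1}(\mathbf e-O_i^*c_i)$. Applying $O_i$ gives $y_i=\Phi_i-D_ic_i$, that is,
\[
\Phi_i=(1-D_i)y_i+D_ie\,.
\]
Consequently $\langle e,\Phi_i\rangle\leq\langle e,y_i\rangle+\frac14\|y_i\|^2+d_i^2+d_i$ and $\|\Phi_i\|^2\leq2\|y_i\|^2+2d_i^2$. Since $d_i\leq1/2$,
\[
\langle e,\Phi_i\rangle+\tfrac18\|\Phi_i\|^2\leq\langle e,y_i\rangle+\tfrac12\|y_i\|^2+2d_i\,.
\]
Sum over $i$ and use \eqref{alg}.
\end{proof}

\begin{lemma}\label{lem:onebody}
Let $\Psi$ be a real trigonometric polynomial with $\hat\Psi(k)=0$ for $|k|\leq K/2$. Then, on $\mathfrak H$,
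\[
\Psi(x)+\frac18\int\Psi(x+z/K)^2\,\mathsf m(\dd z)\geq-4\cdot\one_{|k|>K/8}\,,
\]
where the right-hand side is a Fourier multiplier.
\end{lemma}

\begin{proof}
For $u\in\mathfrak H$ let $u_0(x)=\int\psi(z)u(x-z/K)\,\dd z$, so that $\hat u_0(k)=\chi(4k/K)\hat u(k)$. Then $\int\Psi|u_0|^2=0$. Therefore
\[
\Big|\int\Psi|u|^2\Big|=\Big|\re\int\Psi\,\overline{(u-u_0)}\,(u+u_0)\Big|\leq4\|u-u_0\|_2^2+\frac18\big(\|\Psi u\|_2^2+\|\Psi u_0\|_2^2\big)\,.
\]
The first term is at most $4\sum_{|k|>K/8}|\hat u(k)|^2$. By Cauchy--Schwarz in $z$, the bracket is at most $\iint\Psi(x+z/K)^2|u(x)|^2\,\mathsf m(\dd z)\,\dd x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Fix $K$ and a configuration $(x_1,\dots,x_n)$. Take $\mathcal H=L^2(\mathsf m;\mathbb R)$ and $e=\one_{\{0\}}$. For $i\neq j$ let $O_{ij}$ be the operator with kernel
\[
O_{ij}(z;z')=\frac{20}{K^2}\,v_K\Big(x_i-x_j+\frac{z-z'}K\Big)\,,
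\]
and let $O_{ii}=0$. If the same formula were used for $i=j$, the resulting operator would be nonnegative, since $v_K$ is of positive type. Hence $O\geq-a$ with $a=20K^{-2}\mathsf m(\mathbb R^d)\,v_K(0)$. By \eqref{bernstein}, $v_K(0)\leq CK^s\|v\|_p$, so $a\leq1/2$ if $c_1$ is small. Moreover
\[
\langle\mathbf e,O\mathbf e\rangle=40K^{-2}P_{v_K}\,,\qquad\|O_{ij}\|\leq20K^{-2}v_K^\sharp(x_i-x_j)\,.
\]

The vector $c^{(i)}=(1+O^{(i)})^{-1}\mathbf e$ does not depend on $x_i$. Thus $\Phi_i(z)=\Psi_i(x_i+z/K)$, where
\[
\Psi_i(x)=\frac{20}{K^2}\sum_{j\neq i}\int v_K(x-x_j-z'/K)\,c_j^{(i)}(z')\,\mathsf m(\dd z')\,.
\]
The function $\Psi_i$ is determined by $(x_j)_{j\neq i}$, and its frequencies are among those of $v_K$. So Lemma \ref{lem:onebody} applies in the variable $x_i$, with the other variables fixed, and bounds $\langle e,\Phi_i\rangle+\frac18\|\Phi_i\|^2$ from below. By Lemma \ref{lem:matrix},
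\[
P_{v_K}\geq-\frac{K^2}{10}\sum_i\one_{|k_i|>K/8}-C\sum_i\min\Big\{K^s\|v\|_p\,,\;K^{-2}\sum_{j\neq i}v_K^\sharp(x_i-x_j)^2\Big\}\,.
\]
We sum over $K\geq J$. The series $\sum_{K\geq J}v_K$ converges to $v$ in $L^p$, so the forms converge on $H^1$. Finally, $\sum_{K<8|k|}K^2/10\leq9|k|^2\leq\lambda_k/4$.
\end{proof}

\subsection{The restricted ensemble}

Let $w\in L^p$ be of positive type. Decreasing $p$ if necessary, we assume $d/2<p\leq2$. Fix $\beta\in(1/2,1/s)$. For large $\tau$ let $J$ be dyadic with $\tau^\beta\leq J<2\tau^\beta$, and set
\[
w_\tau=w_{\leq J}\,,\qquad m=\tfrac12\nu\,w_\tau(0)\,,\qquad\theta=(\log\tau)^{-2}\,,\qquad\bar n=\lfloor\tau^2\rfloor\,.
\]
Bernstein's inequality gives $m\leq C\tau^{\beta s-1}$, so $(w_\tau)$ is a regularisation of $w$. By \eqref{UW},
\begin{equation}\label{split}
U_\tau(w)=W_\tau(w_\tau)+Y\,,\qquad Y=\nu^2P_{w_{>J}}-m\rho_0-\epsilon_\tau\,,\qquad\E Y=0\,.
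\end{equation}
Here $\epsilon_\tau=\frac12\sum_k\hat w_{>J}(k)\Pi(k)\leq C\varrho\sum_{|k|>J/2}g(k)$. This decays faster than any power of $\tau$, because $\beta>1/2$. Let $Y'$ equal $Y$ on $\N\leq\bar n$ and $+\infty$ otherwise.

\begin{lemma}\label{lem:high}
For large $\tau$ we have $Z[Y'/\theta]\leq\tau$. Moreover $\nu P_{w_{>J}}\geq-T/2$ on $\N\leq\bar n$.
\end{lemma}

\begin{proof}
For large $\tau$, Proposition \ref{prop:lower} applies to $v=\nu\theta^{-1}w_{>J}$. Using the second entry of the minimum, we get
\begin{equation}\label{second}
P_v\geq-\frac14T^>-\sum_{i\neq j}f(x_i-x_j)\,,\qquad f=C\sum_{K\geq J}K^{-2}(v_K^\sharp)^2\,.
\end{equation}
Let $V=3\bar nf$. By \eqref{bernstein}, $\|V\|_q\leq C\theta^{-2}J^{2s-2-d/q}$ whenever $q\geq1$ and the exponent is negative. Since $s<2$ and $J\geq\tau^{1/2}$, there is $q>d/2$ such that
\begin{equation}\label{Vsmall}
\|V\|_q\to0\,,\qquad\tau^{d/2-1}(\log\tau)\,\|V\|_1\to0\,.
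\end{equation}
By Sobolev's inequality, $V\leq h/2$ for large $\tau$. Hence $\sum_{j\neq i}f(x_i-x_j)\leq h_i/2$ if $n\leq\bar n$. So $P_v\geq-T$ on these sectors, which gives the second claim.

For the first claim, \eqref{second} gives $Y/\theta\geq-B_1-B_2-B_3-1$, where
\[
B_1=\frac\nu4T^>\,,\qquad B_2=\frac m\theta\,\rho_0\,,\qquad B_3=\nu\sum_{i\neq j}f(x_i-x_j)\,.
\]
Let $z_j=\tr(\one_{\N\leq\bar n}\,\ee^{-H_0+3B_j})/\tr\ee^{-H_0}$. The map $\mathcal A\mapsto\log\tr\ee^{\mathcal A}$ is monotone and convex, by the Gibbs variational principle. Hence $Z[Y'/\theta]\leq\ee\,(z_1z_2z_3)^{1/3}$. We have
\[
\log z_1\leq\sum_{|k|>J/8}\big(\ee^{\nu\lambda_k/4}-1\big)^{-1}\to0\,,
\]
and $z_2\leq C$ by \eqref{rho0}, since $m/\theta\to0$. It remains to show that $z_3\leq C\tau^{3/2}$.

We single out one particle, in the manner of L\'evy-Leblond \cite{LL}. On symmetric functions of $1\leq n\leq\bar n$ variables, the form of $3B_3$ is at most that of $\nu\sum_{j\geq2}V(x_j-x_1)$. By the min-max principle, the trace increases if we use the latter form on the larger space $\mathfrak H\otimes\mathfrak H^{(n-1)}$. We then split off $\nu h_1$ by the Golden--Thompson inequality. The remaining operator is diagonal in $x_1$, and its trace over the other variables does not depend on $x_1$. Therefore
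\[
\tr_{\mathfrak H^{(n)}}\ee^{-H_0+3B_3}\leq\tr_{\mathfrak H}\big(\ee^{-\nu h}\big)\;\tr_{\mathfrak H^{(n-1)}}\ee^{-\nu\sum_j(h-V)_j}\,.
\]
Summing over $n$ gives $z_3\leq1+C\tau^{d/2}\ee^\Omega$, where
\[
\Omega=\sum_{\ell\geq1}\frac1\ell\tr\big(\ee^{-\ell\nu(h-V)}-\ee^{-\ell\nu h}\big)\leq\nu\sum_{\ell\geq1}\tr\big(V\ee^{-\ell\nu(h-V)}\big)\,.
\]
The last step uses convexity of the trace in the coupling constant.

For large $\tau$, \eqref{Vsmall} and Khas'minskii's lemma \cite[Section B.1]{Simon} give $\ee^{-t(h-2V)}1\leq2$ for $t\leq1$. Cauchy--Schwarz in the Feynman--Kac formula then gives $\|\ee^{-t(h-V)}\|_{L^2\to L^\infty}\leq Ct^{-d/4}$ for $t\leq1$. Together with $h-V\geq\kappa/2$, this bounds the kernel of $\ee^{-t(h-V)}$ by $Ct^{-d/2}\ee^{-\kappa t/4}$ for all $t>0$. By \eqref{Vsmall},
\[
\Omega\leq C\|V\|_1\,\nu\sum_{\ell\geq1}(\ell\nu)^{-d/2}\ee^{-\kappa\ell\nu/4}\leq C\,\tau^{d/2-1}(\log\tau)\,\|V\|_1\to0\,.\qedhere
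\]
\end{proof}

\begin{proposition}\label{prop:restricted}
The interaction $U_\tau(w)$ restricted to $\N\leq\tau^2$ has classical limit $w$.
\end{proposition}

\begin{proof}
The restricted interaction is $F=W_\tau(w_\tau)+Y'$. We compare it with $F'=W_\tau(w_\tau)$, which has classical limit $w$ by Theorem \ref{thm:reg}. For $a\in\{1,2\}$ write
\[
aF=(1-a\theta)\,W_\tau\Big(\frac{a\,w_\tau}{1-a\theta}\Big)+a\theta\,\frac{Y'}\theta\,.
\]
The potentials $aw_\tau/(1-a\theta)$ form a regularisation of $aw$. By Lemma \ref{lem:path} (iii) and Lemma \ref{lem:high}, $\|\Gamma_l[Y'/\theta]\|_{\Sch^2}\leq\tau^{l+1}$. Since $\tau^\theta\to1$, Lemma \ref{lem:path} (i) and Corollary \ref{cor:exp} (ii) show that $\|\Gamma_l[aF]\|_{\Sch^2}$ stays bounded for each $l$. The same holds for $aF'$. By Lemma \ref{lem:compare} it suffices to prove that $\Delta\to0$.

Since $\E\bar Y=0$, we have $\Delta\leq\mathbb P(\N>\bar n)+2\,\E\bar Y_-$. Jensen's inequality gives
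\[
\E\big[\one_{\N\leq\bar n}\bar Y_-\big]\leq\theta\log\big(1+Z[Y'/\theta]\big)\to0\,.
\]
On $\N>\bar n$ we have $\rho_0\geq\tau/2$. Hence
\[
\E\big[\one_{\N>\bar n}(1+|\bar Y|)\big]\leq\ee^{-\kappa\tau/4}\,\E\big[\ee^{\kappa\rho_0/2}(1+|Y|)\big]\leq C\tau\,\ee^{-\kappa\tau/4}\,.
\]
In the last step we used \eqref{rho0}, and \eqref{wick} for the free state with parameter $\kappa/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unreg}}

The last assertion of the theorem is Proposition \ref{prop:restricted}. Clearly (c) implies (b). If (b) holds, then $H_0+U_\tau(w)$ is bounded below on $\mathcal F$, which gives (a).

Assume (a). By Proposition \ref{prop:restricted} and Lemma \ref{lem:path} (iii), statement (c) follows once we show, for each $r\geq0$, that
\begin{equation}\label{tail}
\tr\big(\one_{\N>\bar n}(\nu\N)^r\,\ee^{-H_0-U_\tau(w)}\big)\big/\tr\ee^{-H_0}\to0\,.
\end{equation}

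Suppose first that $\hat w(0)=0$. Then $\hat w\in\ell^1$ by Theorem \ref{thm:sharp} (iii), whose proof does not use the present theorem. By \eqref{UW}, $U_\tau(w)\geq-C-\kappa\rho_0/4$ on $\N>\bar n$ for large $\tau$. There $\rho_0\geq\nu\N/2\geq\tau/2$, so \eqref{tail} follows from \eqref{rho0}.

Now let $b=\hat w(0)/2>0$. Positive type gives $P_{w_\tau}\geq bn^2-\frac12w_\tau(0)n$. With the second claim of Lemma \ref{lem:high}, we obtain for large $\tau$
\begin{equation}\label{atnbar}
\tfrac12T+\nu P_w\geq\tfrac12b\tau\bar n\qquad\text{on }\mathfrak H^{(\bar n)}\,.
\end{equation}
Take a normalised symmetric $H^1$ function of $n>\bar n$ variables. Let $t$ and $u$ be the expectations of $h_1$ and $w(x_1-x_2)$ in it. Applying \eqref{atnbar} in the first $\bar n$ variables, and stability in all $n$ variables, we get
\[
t+\nu(\bar n-1)u\geq b\tau\,,\qquad t+\tfrac\alpha2(n-1)u\geq-C\,.
\]
If $u\geq0$, the first inequality gives $t+\nu(n-1)u\geq b\tau$. If $u<0$, it gives $t\geq b\tau$, and then the second gives
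\[
t+\nu(n-1)u\geq t-\frac{2\nu}\alpha(t+C)\geq\frac{b\tau}2
\]
for large $\tau$. In both cases the expectation of $\frac12T+\nu P_w$ is at least $b\tau n/4$. Hence, on $\N>\bar n$,
\[
H_0+U_\tau(w)\geq\tfrac12H_0+\tfrac b4\N-C\tau^{-1/2}\N-C\tau\geq\tfrac12H_0+\tfrac b8\N\,.
\]
Finally $\log\tr\ee^{-H_0/2}\leq\sum_k(\ee^{\nu\lambda_k/2}-1)^{-1}\leq C\tau^{3/2}$, while $\N>\tau^2$. This proves \eqref{tail}.\qed

\section{The critical exponent}\label{sec:sharp}

In this section $s=d/p_d$. Thus $s=4/3$ for $d=2$ and $s=\sqrt2$ for $d=3$.

\subsection{The lower bound}

\begin{proposition}\label{prop:stable}
Let $v$ be as in Proposition \ref{prop:lower}, with $p=p_d$. Then
\[
\tfrac12T+P_v\geq-C\|v\|_{p_d}^3\,\N^2\,,
\]
where $C$ depends only on $d$ and $\kappa$.
\end{proposition}

\begin{proof}
Let $\delta=\|v\|_{p_d}\leq1$. We first find $f\geq0$ and exponents $t,q$ such that
\[
K^{-2}(v_K^\sharp)^2\leq CK^{-t}f\quad\text{for all }K\,,\qquad\|f\|_q\leq C\delta^2\,.
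\]
For $d=3$ take $f=(\mathcal Mv)^2$, $t=2$, and $q=p_3/2>1$, and use \eqref{bernstein} and the maximal inequality. For $d=2$ take $f=\sum_KK^{-2/3}(v_K^\sharp)^2$, $t=4/3$, and $q=1$. Then $\|f\|_1\leq C\|v\|_{H^{-1/3}}^2\leq C\delta^2$, by the dual of the embedding $H^{1/3}\subset L^3$.

Let $\vartheta=s/(s+t)$, which equals $1/2$ for $d=2$ and $\sqrt2-1$ for $d=3$. Summing two geometric series gives $\sum_K\min\{AK^s,BK^{-t}\}\leq CA^{1-\vartheta}B^\vartheta$ for $A,B\geq0$. So Proposition \ref{prop:lower} yields
\[
P_v\geq-\frac14T-\sum_iV_i\,,\qquad V_i=C\delta^{1-\vartheta}\Big(\sum_{j\neq i}f(x_i-x_j)\Big)^\vartheta\,.
\]
As a function of $x_i$, we have $\|V_i\|_{q/\vartheta}\leq C\delta^{1+\vartheta}n^\vartheta$, uniformly in the other variables. In both dimensions
\[
\frac{d\vartheta}{2q}=1-\vartheta\,.
\]
This identity determines $p_d$; for $d=3$ it reads $s^2=2$. By the H\"older, Gagliardo--Nirenberg, and Young inequalities, every normalised $u\in H^1(\Lambda)$ satisfies
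\[
\int V_i|u|^2\leq C\|V_i\|_{q/\vartheta}\,\langle u,hu\rangle^{1-\vartheta}\leq\tfrac14\langle u,hu\rangle+C\delta^{1+1/\vartheta}n\,.
\]
Sum over $i$, and note that $1+1/\vartheta\geq3$.
\end{proof}

\subsection{The trial states}

We use Bogoliubov states, as did Dyson \cite{Dyson} and, in this form, Solovej \cite{Sol}.

\begin{lemma}\label{lem:bog}
Let $n>0$ and let $u$ be a real trigonometric polynomial with $\|u\|_2=1$. Let $E$ be the orthogonal projection onto an $M$-dimensional space spanned by real trigonometric polynomials, with $Eu=0$. Put $\varsigma(x)=nu(x)^2+E(x;x)/8$. There is a unit vector in $\mathcal F$ whose expectations are $\langle\N\rangle=n+M/8$, $\langle T\rangle=n\langle u,hu\rangle+\frac18\tr(hE)$, and
\begin{equation}\label{bog}
\langle P_v\rangle=\iint v(x-y)\Big[\frac12\varsigma(x)\varsigma(y)-\frac n4\,u(x)E(x;y)u(y)+\frac5{64}E(x;y)^2\Big]\,\dd x\,\dd y\,.
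\end{equation}
\end{lemma}

\begin{proof}
Choose a real orthonormal basis of the range of $E$. In each of these modes take the squeezed vacuum with $\langle b^*b\rangle=1/8$ and $\langle b^2\rangle=-3/8$. It exists because $(3/8)^2=\frac18(1+\frac18)$. In the mode $u$ take the coherent state of amplitude $\sqrt n$, and leave all other modes empty. Then $c(x)=b(x)-\sqrt n\,u(x)$ is centred and quasi-free, with $\langle c^*(x)c(y)\rangle=\frac18E(x;y)$ and $\langle c(x)c(y)\rangle=-\frac38E(x;y)$. Wick's theorem gives the formulas.
\end{proof}

The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:set}
Let $L$ be a large integer and $R=\lceil L^{2/s-1}\rceil$. There is a symmetric set $S\subset\{k\in\mathbb Z^d:0<|k|_\infty\leq R\}$ such that $M=|S|$ and $D=\sum_{k\in S}e_k$ satisfy
\[
cL^2R^{-2}\leq M\leq CL^2R^{-2}\,,\qquad\|D\|_{p_d}\leq CMR^{-s}\,.
\]
\end{lemma}

\begin{proposition}\label{prop:block}
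For every large integer $L$ there is a trigonometric polynomial $v^{(L)}$ of positive type, with frequencies in $|k|_\infty\geq3L$, such that
\[
\|v^{(L)}\|_p\leq CL^{s-d/p}\qquad\text{for }1\leq p\leq p_d\,.
\]
Moreover there is a state as in Lemma \ref{lem:bog} in which
\[
\langle\N\rangle+\langle T\rangle+\langle P_1\rangle\leq CL^4\,,\qquad\langle P_{v^{(L)}}\rangle\leq-cL^4\,,
\]
where $P_1=\N(\N-1)/2$.
\end{proposition}

\begin{proof}
With $S,M,D$ from Lemma \ref{lem:set}, let
\[
u=(2L+1)^{-d/2}\sum_{|k|_\infty\leq L}e_k\,,\qquad v^{(L)}(x)=\frac{L^2}M\,D(5Lx)\,\frac{u(x)^2}{u(0)^2}\,.
\]
Then $v^{(L)}$ is of positive type, has the stated frequencies, and $\|v^{(L)}\|_\infty=L^2$. If $F$ is integrable and $F'$ has frequencies in $|k|_\infty\leq4L$, then
\begin{equation}\label{scales}
\int F(5Lx)\,F'(x)\,\dd x=\int F\,\int F'\,.
\end{equation}
Since $u^2\leq u(0)^2=(2L+1)^d$, this gives $\|v^{(L)}\|_p^p\leq(L^2/M)^p\|D\|_p^p\,u(0)^{-2}$. Hence $\|v^{(L)}\|_p\leq CL^2R^{-s}L^{-d/p}\leq CL^{s-d/p}$.

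By \eqref{scales}, the functions $ue_{5Lk}$, $k\in S$, are orthonormal and orthogonal to $u$. Their span is closed under conjugation. Its projection has kernel $E(x;y)=u(x)u(y)D(5L(x-y))$. We apply Lemma \ref{lem:bog} with $n=L^2$. Since $\langle u,hu\rangle\leq CL^2$, $\tr(hE)\leq CML^2R^2$, and $M=o(L^2)$, the bounds on $\langle\N\rangle$, $\langle T\rangle$ and $\langle P_1\rangle$ follow.

Now take $v=v^{(L)}$ in \eqref{bog}. The first term vanishes, because $\varsigma$ is a multiple of $u^2$ and so has frequencies in $|k|_\infty\leq2L$. The third term is at most $L^2M=o(L^4)$. For the second term, \eqref{scales} and $\int D^2=M$ give
\[
\iint v^{(L)}(x-y)\,u(x)E(x;y)u(y)\,\dd x\,\dd y=\frac{L^2}{u(0)^2}\int u^2\,(u^2*u^2)=\frac{L^2}{u(0)^2}\sum_k\widehat{u^2}(k)^3\geq8^{-d}L^2\,.
\]
In the last step we used $\widehat{u^2}\geq0$ and $\widehat{u^2}(k)\geq2^{-d}$ for $|k|_\infty\leq L$.
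\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}

(i) We have $\|w_{>J}\|_{p_d}\to0$ as $J\to\infty$. For a large fixed $J$, Proposition \ref{prop:stable} applied to $v=\nu w_{>J}$ gives $\frac12T+\nu P_{w_{>J}}\geq-\frac14\nu\hat w(0)\N^2$. Also $P_{w_{\leq J}}\geq\frac12\hat w(0)\N^2-C\N$. Hence
\[
H_0+U_\tau(w)\geq\tfrac12H_0+\tfrac14\nu^2\hat w(0)\N^2-C(\tau)(\N+1)\,,
\]
and $Z[U_\tau(w)]<\infty$ for every $\tau$. The convergence follows from Theorem \ref{thm:unreg}.

(ii) Let $w=1+\sum_{j\geq1}(\log L_j)\,v^{(L_j)}$, where $L_j\geq2^j$. By Proposition \ref{prop:block}, the series converges in $L^p$ for every $p<p_d$. Its sum is of positive type and $\hat w(0)=1$. Let $\langle\cdot\rangle_j$ be the state associated with $L_j$.

We choose the $L_j$ recursively so that two conditions hold. First,
\[
1+\sum_{i<j}L_i^2\log L_i\leq j^{-1}\log L_j\,.
\]
Second, $\langle P_{v^{(L_i)}}\rangle_j=0$ for $i>j$. The latter holds once $L_i$ is large, because the bracket in \eqref{bog} is a trigonometric polynomial. For any $\alpha,A>0$ we then have
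\[
\langle T+\alpha P_w+A\N\rangle_j\leq L_j^4\Big(C(1+A)+\alpha\big(Cj^{-1}-c\big)\log L_j\Big)\to-\infty\,.
\]
So $w$ is not stable.

(iii) A potential of positive type is bounded if and only if $\hat w\in\ell^1$. So here $\sum_k\hat w(k)=\infty$. Apply Lemma \ref{lem:bog} with $u=1$ and with $E$ the projection onto the frequencies $0<|k|\leq R$. Since $\varsigma$ is constant and $\hat w(0)=0$,
\[
\langle T+\alpha P_w+A\N\rangle\leq n\Big(\kappa+A-\frac\alpha4\sum_{|k|\leq R}\hat w(k)\Big)+C(R,\alpha,A)\,.
\]
Choose $R$ so that the bracket is negative, and let $n\to\infty$.\qed

\appendix
\section{Proofs of auxiliary results for the interaction potential}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:Lp}]
We may assume $p\leq2$. The Hausdorff--Young inequality gives $\sum_k|\hat v(k)|/\lambda_k\leq\|v\|_p\|\lambda^{-1}\|_{\ell^p}$, and the last norm is finite for $p>d/2$.

For the example, let $\varphi$ be the self-convolution of a nonzero, nonnegative, even smooth function with small support near $0$. Put
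\[
w(x)=\sum_{j\geq1}j^{d-4}\,4^j\,\varphi(2^jx)\qquad\text{for }x\in[-1/2,1/2]^d\,.
\]
Then $w$ is of positive type and $0\leq w(x)\leq C|x|^{-2}\big|\log|x|\big|^{d-4}$, so $w\in L^{d/2}$. The Fourier coefficients of $4^j\varphi(2^j\cdot)$ are at least $c\,2^{(2-d)j}$ for $|k|\leq c\,2^j$. So the $j$-th term contributes at least $c/j$ to $\sum_k\hat w(k)/\lambda_k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:set}]
Let $D_R=\sum_{0<|k|_\infty\leq R}e_k$. The standard bound for the Dirichlet kernel gives $\|D_R\|_{p_d}\leq CR^{d-s}$. For $d=2$, the number $L^2R^{-2}$ is comparable to $R^2$, and we take $D=D_R$.

For $d=3$, the number $L^2R^{-2}$ is comparable to $R^{2s}$, and $2s<3$. We select $S$ at random, as in the construction of $\Lambda(p)$ sets \cite{Bou89}. Keep each pair $\pm k$ independently with probability $R^{2s-3}$. The mean of $D$ is $R^{2s-3}D_R$, whose $L^{p_3}$ norm is at most $CR^s$. At each point, $D$ minus its mean is a sum of independent centred variables bounded by $2$, with total variance at most $CR^{2s}$. Its fourth moment is therefore at most $CR^{4s}$. Note that $M=D(0)$ and $p_3<4$. By Markov's inequality, with positive probability $M$ is comparable to $R^{2s}$ and $\|D\|_{p_3}\leq CR^s\leq CMR^{-s}$.
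\end{proof}

\begin{thebibliography}{99}
\bibitem{BG} N.~Barashkov, M.~Gubinelli, \emph{A variational method for $\Phi^4_3$}, Duke Math. J. \textbf{169} (2020), 3339--3415.
\bibitem{Bou89} J.~Bourgain, \emph{Bounded orthogonal systems and the $\Lambda(p)$-set problem}, Acta Math. \textbf{162} (1989), 227--245.
\bibitem{Bou97} J.~Bourgain, \emph{Invariant measures for the Gross-Pitaevskii equation}, J. Math. Pures Appl. \textbf{76} (1997), 649--702.
\bibitem{Bri} B.~Bringmann, \emph{Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity I: measures}, Stoch. Partial Differ. Equ. Anal. Comput. \textbf{10} (2022), 1--89.
\bibitem{CLY} J.~G.~Conlon, E.~H.~Lieb, H.-T.~Yau, \emph{The $N^{7/5}$ law for charged bosons}, Comm. Math. Phys. \textbf{116} (1988), 417--448.
\bibitem{Dyson} F.~J.~Dyson, \emph{Ground-state energy of a finite system of charged particles}, J. Math. Phys. \textbf{8} (1967), 1538--1545.
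\bibitem{FKSS17} J.~Fr\"ohlich, A.~Knowles, B.~Schlein, V.~Sohinger, \emph{Gibbs measures of nonlinear Schr\"odinger equations as limits of many-body quantum states in dimensions $d\leq3$}, Comm. Math. Phys. \textbf{356} (2017), 883--980.
\bibitem{FKSS22} J.~Fr\"ohlich, A.~Knowles, B.~Schlein, V.~Sohinger, \emph{The mean-field limit of quantum Bose gases at positive temperature}, J. Amer. Math. Soc. \textbf{35} (2022), 955--1030.
\bibitem{FKSSloop} J.~Fr\"ohlich, A.~Knowles, B.~Schlein, V.~Sohinger, \emph{Interacting loop ensembles and Bose gases}, Ann. Henri Poincar\'e \textbf{24} (2023); arXiv:2012.05110.
\bibitem{FKSS25} J.~Fr\"ohlich, A.~Knowles, B.~Schlein, V.~Sohinger, \emph{The Euclidean $\phi^4_2$ theory as a limit of an interacting Bose gas}, J. Eur. Math. Soc. \textbf{27} (2025).
\bibitem{Gin} J.~Ginibre, \emph{Some applications of functional integration in statistical mechanics}, in: Statistical Mechanics and Quantum Field Theory (Les Houches 1970), Gordon and Breach, 1971.
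\bibitem{LL} J.-M.~L\'evy-Leblond, \emph{Nonsaturation of gravitational forces}, J. Math. Phys. \textbf{10} (1969), 806--812.
\bibitem{LNR15} M.~Lewin, P.~T.~Nam, N.~Rougerie, \emph{Derivation of nonlinear Gibbs measures from many-body quantum mechanics}, J. \'Ec. Polytech. Math. \textbf{2} (2015), 65--115.
\bibitem{LNR21} M.~Lewin, P.~T.~Nam, N.~Rougerie, \emph{Classical field theory limit of many-body quantum Gibbs states in 2D and 3D}, Invent. Math. \textbf{224} (2021), 315--444.
\bibitem{Liang} H.~Liang, \emph{An upper-symbol approach to $\Phi^4_d$ limits of Bose gases}, Preprint arXiv:2609.26518.
\bibitem{NZZ25} P.~T.~Nam, R.~Zhu, X.~Zhu, \emph{$\Phi^4_3$ theory from many-body quantum Gibbs states}, Preprint arXiv:2502.04884.
\bibitem{NZZ26} P.~T.~Nam, R.~Zhu, X.~Zhu, \emph{Derivation of Gibbs measure from Gibbs state with the fractional Bessel interaction in two dimensions}, Preprint arXiv:2604.21583.
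\bibitem{OOT} T.~Oh, M.~Okamoto, L.~Tolomeo, \emph{Focusing $\Phi^4_3$-model with a Hartree-type nonlinearity}, Mem. Amer. Math. Soc. \textbf{304} (2024).
\bibitem{Simon} B.~Simon, \emph{Schr\"odinger semigroups}, Bull. Amer. Math. Soc. \textbf{7} (1982), 447--526.
\bibitem{Soh} V.~Sohinger, \emph{A microscopic derivation of Gibbs measures for nonlinear Schr\"odinger equations with unbounded interaction potentials}, arXiv:1904.08137.
\bibitem{Sol} J.~P.~Solovej, \emph{Upper bounds to the ground state energies of the one- and two-component charged Bose gases}, Comm. Math. Phys. \textbf{266} (2006), 797--818.
\bibitem{Tal} M.~Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. \textbf{6} (1996), 587--600.
\end{thebibliography}

\end{document}
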